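\documentclass[a4paper,twoside,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{cond}{Conditions}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Stahl's theorem for divergent series]{Stahl's theorem for divergent series and the summation of Laplace's expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Convergence in capacity is established for the diagonal Pad\'e approximants of factorially divergent series, without any assumption of positivity. The sum of the series is required to have one Stokes line, with a jump $\exp(-\omega z^k+o(z^k))$ where $k\ge\frac12$, and to continue along all paths avoiding a set of capacity zero. The approximants then converge outside a uniquely determined system of cuts, and the exact rate is found. The bound on $k$ is best possible. As a consequence, the expansions of integrals
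\[
\int_0^\infty \exp\left(-zp(t)+z^{\nu/\mu}r(t)\right)q(t)dt
\]
with complex polynomials $p$, $q$, $r$ are summed by continued fractions whenever one adjacent saddle screens the others. A modified procedure sums them for every configuration of saddles. The theorem also covers the divergent formal solutions, at a singularity of rank one with distinct exponents, of all second order linear differential equations with rational coefficients.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{intro}

The series produced by Laplace's method usually diverge. This is true of the classical expansion, and also of the expansion in powers of $z^{-1/\mu}$ that Nemes \cite{Nemes} established for the integrals
\begin{equation}\label{I}
\int_a^b \exp\left(-zp(t)+z^{\nu/\mu}r(t)\right)q(t)dt
\end{equation}
which govern transition regions. At a given $z$, truncation therefore yields limited accuracy. The aim of Dingle's work \cite{Dingle}, from which these expansions come, was to recover the function itself from its divergent series. The oldest device for doing so, used by Euler and by Laplace, is to convert the series into a continued fraction, that is, to form its diagonal Pad\'e approximants. It needs only rational operations on the coefficients, and it is in constant use in numerical analysis and physics.

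There are two general convergence theories for these approximants. The first is due to Stieltjes \cite{Stieltjes} and Carleman (see \cite[Ch.~5]{BGM}). It allows the series to diverge, but the coefficients must be the moments of a positive measure. L\'opez Lagomasino \cite{Lopez1,Lopez2} and Bello-Hern\'andez \cite{Bello} extended it to the sum of such a series and a rational function. The known results for complex measures, such as \cite{BY}, assume compact support, so that the series converges. The second theory is that of Stahl \cite{Stahl}; see Komlov \cite{Komlov} for a correction to the construction of its extremal set. It needs no positivity. If a function is analytic at infinity and continues along all paths avoiding a compact set of capacity zero, then its approximants converge in capacity outside a cut of minimal capacity. Here again the series must converge.

A typical expansion of \eqref{I} is divergent and has complex coefficients, so neither theory applies. Apart from special families with explicit recurrences, we know of no convergence theorem for the approximants of such expansions. In this paper we prove an analogue of Stahl's theorem for divergent series, and use it to sum the expansions of Laplace and Nemes.

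Some notation is needed. Given a formal series $\widehat f(z)=\sum_{m\ge0}c_mz^{-m}$, there are polynomials $P_n$ and $Q_n\not\equiv0$ of degree at most $n$ with
\begin{equation}\label{pade}
Q_n(z)\widehat f(z)-P_n(z)=\mathcal O\left(z^{-n-1}\right).
\end{equation}
The quotient $[n/n]_{\widehat f}=P_n/Q_n$ is unique, and is the $n$th diagonal Pad\'e approximant. Functions $h_n$ converge to $h$ \emph{in capacity} in an open set if, for every compact subset $K$ and every $\varepsilon>0$, the logarithmic capacity of $\{z\in K:|h_n-h|>\varepsilon\}$ tends to zero. Our hypotheses concern a function $f$ attached to $\widehat f$ and positive constants $Z$, $\delta$, $\omega$ and $k$.

\begin{cond}\label{cond}
\begin{enumerate}[(i)]
\item The function $f(z)$ is analytic for $|z|>Z$, $-\delta<\arg z<2\pi+\delta$, and $f(z)\sim\widehat f(z)$ uniformly as $z\to\infty$ in this sector.
\item For $|z|>Z$ and $|\arg z|<\delta$,
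\[
f(z)-f\left(ze^{2\pi i}\right)=e^{-V(z)},
\]
where $V$ is analytic, $V(z)/z^k\to\omega$ uniformly as $z\to\infty$, and $k\ge\frac12$.
\item There is a closed set $E\subset\mathbb C$ of capacity zero such that $f$ continues meromorphically along every path in $\mathbb C\setminus E$.
\end{enumerate}
\end{cond}

The germs obtained in (iii) form a connected unbranched covering $X$ of $\mathbb C\setminus E$. It has countably many sheets, and by (ii) at least two. Put
\[
M_0(z)=\Re\sqrt{-z}=\left|\Im z^{1/2}\right|.
\]
We call $(D,f_D,M)$ a \emph{symmetric triple} if it has the following properties.
\begin{enumerate}[(a)]
\item $M$ is continuous and non-negative on $\mathbb C\setminus E$, and $M-M_0$ is bounded. The set $D=\{M>0\}$ is connected, and $M$ is harmonic in $D$.
\item $f_D$ is a single-valued branch of $f$ in $D$. It equals $f(z)$, $0<\arg z<2\pi$, wherever $M_0(z)$ is sufficiently large.
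\item The function on $X$ which equals $-M$ at the germs of $f_D$, and $M$ at all other germs, is subharmonic.
\end{enumerate}
Finally, let
\begin{equation}\label{Lambda}
a_n=\left(\frac{2\sqrt\pi\,\Gamma(k)\,n}{\omega\,\Gamma\left(k+\frac12\right)}\right)^{1/k},\qquad
\Lambda_n=\begin{cases}\dfrac{4k}{2k-1}\dfrac{n}{\sqrt{a_n}}&\text{if } k>\frac12,\\[2ex] \dfrac\omega\pi\log n&\text{if } k=\frac12.\end{cases}
\end{equation}

\begin{theorem}\label{thm1}
Under Conditions \ref{cond}, there is exactly one symmetric triple $(D,f_D,M)$, and
\begin{equation}\label{main}
\frac1{\Lambda_n}\log\left|f_D(z)-[n/n]_{\widehat f}(z)\right|\to-2M(z)
\end{equation}
in capacity in $D$. In particular, $[n/n]_{\widehat f}\to f_D$ in capacity in $D$. The zero counting measure of $Q_n$, divided by $\Lambda_n$, converges locally weakly to the Riesz measure of $M$.

Apart from $E$ and a discrete subset of $\mathbb C\setminus E$, the complement of $D$ is locally an analytic arc. If $E=\{0\}$, then $D=\mathbb C\setminus[0,+\infty)$ and $M=M_0$.
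\end{theorem}

\paragraph{\emph{Remarks}}
\begin{enumerate}
\item The phase of the jump may be unbounded on the Stokes line. For example, $V(z)=\omega z-\alpha z^{\nu/\mu}$ is allowed for any complex $\alpha$ when $\nu<\mu$. Jumps of this kind arise from \eqref{I}.
\item When $k=1$, the error is $\exp\left(-(4+o(1))\sqrt{\omega n}\,M(z)\right)$. The function $M$ is a Martin function of $D$, and takes the place of the Green function in Stahl's theorem. Property (c) expresses the symmetry of the cuts.
\item The cuts are trajectories $\Psi(z)dz^2<0$ of the analytic function $\Psi=(2\,\partial M/\partial z)^2$. If $E$ is finite, then $\Psi$ is rational, its poles are simple and lie in $E$, and $\Psi(z)\sim-1/(4z)$ at infinity. This is proved in Subsection \ref{cuts}.
\item The theorem is false for every $k<\frac12$; see Subsection \ref{fail}.
\end{enumerate}

We now turn to the integrals \eqref{I}, with $a=0$. Let $p$, $q$ and $r$ be complex polynomials with $\deg r\le\deg p$. Suppose that $p$ has a zero of exact order $\mu\ge1$ at the origin, and that $r$ vanishes there to order at least $\nu$, where $0\le\nu<\mu$ is an integer. The choice $r=0$ gives the classical method of steepest descents.

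Let $t(w)$ be a local inverse of $w=p(t)^{1/\mu}$, continued along the rays from $w=0$. The continuation is stopped at finitely many points $w_1,\dots,w_N$, at which $t(w)$ reaches saddle points $t_1,\dots,t_N$ of $p$. These are the adjacent saddles, and the numbers $\omega_i=w_i^\mu=p(t_i)$ are the singulants \cite{BH,Dingle}. Write $z=u^\mu$. If the ray $\arg w=\theta$ contains no $w_i$, then \cite[Theorem 1.1]{Nemes} gives
\begin{equation}\label{F}
u\int_0^{\infty e^{i\theta}}\exp\left(-u^\mu w^\mu+u^\nu r(t(w))\right)q(t(w))t'(w)dw\sim\sum_{m=0}^\infty\frac{c_m}{u^m}
\end{equation}
as $u\to\infty$, uniformly in closed subsectors of $|\arg u+\theta|<\pi/(2\mu)$. The $c_m$ are finite combinations of Fax\'en integrals, and do not depend on $\theta$.

For $s=1$ or $s=2$, put $L=s\mu$ and
\begin{equation}\label{Pi}
\widehat f_j(\zeta)=\sum_{m=0}^\infty\frac{c_{j+Lm}}{\zeta^m}\quad(0\le j<L),\qquad \Pi_n(u)=\sum_{j=0}^{L-1}u^{-j}\,[n/n]_{\widehat f_j}\left(u^L\right).
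\end{equation}
Let $F_l(u)$ be the left-hand side of \eqref{F} with $\theta=-(2l+1)\pi/L$, continued analytically, and let $S_l$ be the sector $2\pi l/L<\arg u<2\pi(l+1)/L$. A rotation of $u$, absorbed into $p$ and $r$, rotates all the $w_i$. We may therefore assume that $w_1>0$.

\begin{theorem}\label{thm2}
Suppose that $t_1$ is a simple saddle, $q(t_1)\ne0$ and $w_1>0$. Suppose also that $t_1$ screens the other adjacent saddles, in the sense that for $2\le i\le N$,
\begin{equation}\label{screen}
\Re(\omega_i/\omega_1)>1\quad\text{if } s=1,\qquad\qquad \left|\Re(\omega_i/\omega_1)\right|>1\quad\text{if } s=2.
\end{equation}
Then every $\widehat f_j$ satisfies Conditions \ref{cond} with $k=1/s$, $\omega=\omega_1$ and a finite set $E$. Hence $\Pi_n$ converges in capacity outside the cuts given by Theorem \ref{thm1}, and its limit equals $F_l(u)$ when $u\in S_l$ and $M_0(u^L)$ is large.

If $\deg r<\deg p$, then $\Pi_n\to F_l$ in capacity in the whole of $S_l$, for every $l$. Outside sets whose capacity tends to zero, the error of each approximant in \eqref{Pi} is
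\[
\exp\left(-(4+o(1))\sqrt{\omega n}\left|\Im z^{1/2}\right|\right)\quad\text{if } s=1,\qquad\qquad n^{-(2\omega/\pi+o(1))|\Im z|}\quad\text{if } s=2.
\]
\end{theorem}

Condition \eqref{screen} is empty at a simple saddle of a cubic phase. It holds with $s=2$ if the singulants are real and $\omega_1$ has strictly the smallest modulus. It also holds if $t_1$ is close to coalescing with the endpoint, provided that the directions of the large numbers $\omega_i/\omega_1$ stay away from the imaginary axis. When it fails, a screen can be supplied artificially.

\begin{cor}\label{cor}
Let the adjacent saddles be arbitrary. Rotate so that no $\omega_i$ is purely imaginary, choose $0<\omega<\min_i|\Re\omega_i|$, and let
\[
\widehat G(\zeta)=\sum_{m=0}^\infty\frac{(2m+1)!}{\omega^{2m}\zeta^{m+1}}.
\]
Take $s=2$, and replace $[n/n]_{\widehat f_j}$ in \eqref{Pi} by $[n/n]_{\widehat f_j+\widehat G}-[n/n]_{\widehat G}$. Then the statements of Theorem \ref{thm2} on the convergence of $\Pi_n$ hold.
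\end{cor}

The proof of Theorem \ref{thm1} involves two scales. Most poles of the approximants lie at distances comparable with $a_n$, but convergence is decided by the $\mathcal O(\Lambda_n)=o(n)$ poles in a bounded region. The $n$th root asymptotics of Stahl and of Gonchar and Rakhmanov \cite{GR} do not detect these. On the large scale we borrow the $g$-function and the opening of lenses from Riemann--Hilbert analysis \cite{DKMVZ,Vanlessen}. A maximum principle replaces the parametrices, and yields upper bounds only. On the bounded scale we show that these bounds already determine the limit. For this we use the subharmonic approach to value distribution of Eremenko and Sodin \cite{ES,EFS}, together with arguments familiar from harmonic maps into trees and segregation problems \cite{GS,CTV}.

Section \ref{proof1} contains the proof of Theorem \ref{thm1}, and Section \ref{proof2} those of Theorem \ref{thm2} and Corollary \ref{cor}. Examples follow in Section \ref{examples}, and Section \ref{conclusion} records what is left open. Two appendices supply facts from potential theory and the estimates for the $g$-function.

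\section{Proof of Theorem \ref{thm1}}\label{proof1}

Throughout, $n$ is large, and $c$ and $C$ are positive constants independent of $n$. After changing $Z$ and $\delta$, we may assume that $(k+3)\delta<\frac1{10}$, and that Conditions (i) and (ii) hold with $Z/2$ and $3\delta$ in place of $Z$ and $\delta$. We write $R_n=Q_nf-P_n$.

\subsection{The auxiliary function} Put
\[
\sigma=\frac Z{a_n},\qquad \gamma=\frac{k\omega a_n^k}{n}=\frac{2\sqrt\pi\,\Gamma(k+1)}{\Gamma\left(k+\frac12\right)},\qquad dm(t)=\frac{dt}{\sqrt{t(1-t)}},
\]
so that $\gamma\int_0^1t^kdm(t)=2\pi$. We use the variable $x=z/b$, where $b=\beta a_n$ and $\beta$ is a complex number near $1$. Let $V_n(x)=V(bx)$ and $T(x)=xV_n'(x)/n$. We choose $\beta$ so that
\begin{equation}\label{MRS}
\frac1{2\pi}\int_\sigma^1T(t)dm(t)=1.
\end{equation}
By Condition (ii) and Cauchy's estimate, $zV'(z)\sim k\omega z^k$. The left-hand side of \eqref{MRS} is therefore an analytic function of $\beta$ that tends to $\beta^k$ uniformly near $\beta=1$. Hurwitz's theorem provides solutions $\beta=\beta_n\to1$.

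Define $g$ in $\mathbb C\setminus(-\infty,1]$ by
\begin{equation}\label{g}
g'(x)=\frac n{2\pi}\sqrt{\frac{x-1}x}\int_\sigma^1\frac{T(t)dm(t)}{x-t},\qquad g(1)=\tfrac12V_n(1).
\end{equation}
The square root is analytic off $[0,1]$ and tends to $1$ at infinity. By \eqref{MRS}, $e^{g}$ is analytic off $[0,1]$, and $x^{-n}e^{g(x)}$ has a finite non-zero limit at infinity. Plemelj's formula shows that the boundary values from above and below satisfy
\begin{equation}\label{jump}
g_+(x)+g_-(x)=V_n(\max(x,\sigma))\qquad(0\le x\le1).
\end{equation}
Let $\Sigma=\{|x|\ge2\sigma,\ |\arg x|\le\delta\}$, and put $\varphi=2g-V_n$ on $\Sigma\setminus[0,1]$. We denote by $\mathbf L(\theta)$ the rhombus $\{|\arg x|\le\theta,\ |\arg(1-x)|\le\theta\}$. The following estimates are proved in Appendix \ref{appB}.

\begin{lemma}\label{lem1}
For each fixed $K>2$,
\begin{equation}\label{A}
\Re g(x)=\Lambda_n\left(M_0(a_nx)+o(1)\right)\qquad\text{uniformly for } 2\sigma\le|x|\le K\sigma.
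\end{equation}
Moreover, there is a constant $K_0>2$ such that
\begin{align}
\Re\varphi(x)&\ge cn|x|^{1/2}|x-1|^{3/2}&&\text{for } x\in\mathbf L(\delta)\setminus\mathbf L(\delta/4),\ |x|\ge K_0\sigma,\label{B}\\
\Re\varphi(x)&\le-cn|x|^{k-3/2}|x-1|^{3/2}&&\text{for } |\arg(x-1)|\le\delta,\label{C}\\
|\varphi(x)|&\le Cn|x-1|^{3/2}&&\text{for } |x-1|\le\delta/2.\label{D}
\end{align}
\end{lemma}

\subsection{Upper bounds} Put $Z_1=3K_0Z$. We normalize $P_n$ and $Q_n$ so that the largest value of $\max(|P_n|,|Q_n|)$ on $|z|\le Z_1$ is $1$.

\begin{lemma}\label{lem2}
There is a constant $C$ such that
\begin{equation}\label{upper}
\log|Q_n(z)|\le\Lambda_n\left(M_0(z)+C+o(1)\right),\qquad \log|R_n(z)|\le\Lambda_n\left(-M_0(z)+C+o(1)\right)
\end{equation}
for $|z|\ge Z_1$ and $0\le\arg z\le2\pi$. The terms $o(1)$ are uniform on bounded sets.
\end{lemma}

\begin{proof}
Write $Q=Q_n(bx)$ and $R=R_n(bx)$, where $0<\arg x<2\pi$. In $\Sigma$, let $R_+=R_n(bx)$ and $R_-=R_n(bxe^{2\pi i})$. Then
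\begin{equation}\label{RR}
R_+-R_-=Qe^{-V_n}.
\end{equation}
By \eqref{jump}, $g_+$ extends analytically to $\mathbf L(\delta)\cap\Sigma\setminus\{1\}$, as $g$ in the upper half-plane and as $V_n-g$ in the lower one. The same holds for $g_-=V_n-g_+$. For $|x|\ge K_0\sigma$, define
\[
\Phi=\begin{cases}\left(Qe^{-g},\,Re^{g}\right)&\text{outside } \mathbf L(\delta/2)\cup[1,+\infty),\\ \left(R_-e^{g_-},\,R_+e^{g_+}\right)&\text{inside } \mathbf L(\delta/2).\end{cases}
\]
Let $Y=\log\|\Phi\|$, with the Euclidean norm. On the dividing lines we give $Y$ its upper limit.

We first show that $Y$ is nearly subharmonic. Put $\epsilon=n^{-2/3}$ and
\[
\ell(x)=\min(|x|,|x-1|+\epsilon),\qquad \eta(x)=\begin{cases}\sigma^2/\ell(x)^2&\text{if } |x|\le\frac12,\\ \epsilon^2/\ell(x)^2&\text{if } |x|>\frac12.\end{cases}
\]
For $|x_0|\ge2K_0\sigma$, let $B$ be the disc with centre $x_0$ and radius $\delta\ell(x_0)/100$. We claim that on $B$ the function $Y$ differs by at most $C\eta(x_0)$ from $\log\|\widetilde\Phi\|$, for some analytic vector $\widetilde\Phi$.

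If $|x_0-1|\le\epsilon$, take $\widetilde\Phi=(Qe^{-V_n/2},R_+e^{V_n/2})$. By \eqref{D}, $g-V_n/2$ is bounded on $B$, so \eqref{RR} makes the two norms comparable. This suffices, because $\eta(x_0)\ge\frac14$.

Now let $|x_0-1|>\epsilon$. If $B$ meets no dividing line, take $\widetilde\Phi=\Phi$. If $B$ meets the upper boundary of $\mathbf L(\delta/2)$, then it lies in the upper part of $\mathbf L(\delta)\setminus\mathbf L(\delta/4)$. There \eqref{RR} reads
\[
Qe^{-g}=-R_-e^{g_-}+e^{-\varphi}R_+e^{g_+},
\]
while $Re^g=R_+e^{g_+}$. The two definitions of $Y$ thus differ by at most $|e^{-\varphi}|$. The lower boundary is treated in the same way. If $B$ meets $[1,+\infty)$, then it lies in the sector $|\arg(x-1)|\le\delta$. There
\[
R_+e^g-R_-e^g=e^{\varphi}Qe^{-g},
\]
so $Y$ differs from $\log\|(Qe^{-g},R_+e^g)\|$ by at most $|e^{\varphi}|$. By \eqref{B} and \eqref{C}, the error in each case is at most $e^{-|\Re\varphi|}$. Since $k\ge\frac12$, we have $n\sigma^{1/2}\ge c$, and the same inequalities give $|\Re\varphi|\ge c\,\eta(x_0)^{-1/4}$ on $B$. The claim follows.

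Next consider the function
\[
\psi(x)=\log\left(|x|^2+\sigma^2\right)+\log\left(|x-1|^2+\epsilon^2\right)-5\log|x|.
\]
On $B$ its Laplacian is
\[
\frac{4\sigma^2}{(|x|^2+\sigma^2)^2}+\frac{4\epsilon^2}{(|x-1|^2+\epsilon^2)^2}\ge c\frac{\eta(x_0)}{\ell(x_0)^2},
\]
so its mean over $B$ exceeds $\psi(x_0)$ by at least $c\eta(x_0)$. Hence, for a large constant $A$ independent of $n$, the mean of $Y+A\psi$ over $B$ is strictly greater than its value at $x_0$.

By \eqref{pade} and Condition (i), $\Phi$ is bounded as $x\to\infty$, whereas $\psi\to-\infty$. Thus $Y+A\psi$ attains a maximum on $|x|\ge K_0\sigma$, and it can do so only in the annulus $K_0\sigma\le|x|\le2K_0\sigma$. In that annulus $Y\le C\Lambda_n$, by the normalization and \eqref{A}. For fixed $K$, the oscillation of $\psi$ on $K_0\sigma\le|x|\le K\sigma$ is bounded independently of $n$. Consequently
\[
Y(x)\le\Lambda_n(C+o(1))\qquad(K_0\sigma\le|x|\le K\sigma),
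\]
with $C$ independent of $K$.

Outside $\mathbf L(\delta/2)$, the bounds \eqref{upper} now follow from \eqref{A} and $\beta_n\to1$. Inside, \eqref{A} gives $\Re g_\pm=\pm\Lambda_n(\Im z^{1/2}+o(1))$. This bounds $R_\pm$, and \eqref{RR} then bounds $Q$.
\end{proof}

\subsection{Passage to the limit}\label{limit} The facts (P1)--(P5) used below are stated in Appendix \ref{appA}. Consider
\[
U_n=\frac{\log\max(|P_n|,|Q_n|)}{\Lambda_n},\quad u_n=\frac{\log|Q_n|}{\Lambda_n}\quad\text{on } \mathbb C,\qquad v_n=\frac{\log|Q_nf-P_n|}{\Lambda_n}\quad\text{on } X.
\]
The functions $U_n$ and $u_n$ are subharmonic. They are locally uniformly bounded above, by Lemma \ref{lem2} and the maximum principle. The same is true of $v_n$, once we add, near a pole of $f$, the term $\Lambda_n^{-1}\log|d|$ with $d$ a local denominator of $f$. This term tends to zero in $L^1_{\rm loc}$.

By (P1), every subsequence has a further subsequence along which the three functions have limits $U$, $u$ and $v$, each subharmonic or identically $-\infty$. The normalization gives $U\not\equiv-\infty$.

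Over a disc in $\mathbb C\setminus E$, let $f^{(i)}$ be the distinct branches of $f$, and let $v^{(i)}$ be the corresponding branches of $v$. We call $u$ and the $v^{(i)}$ the \emph{members}. Outside a discrete set, any two of the linear forms $Q_n$ and $Q_nf^{(i)}-P_n$ in $(P_n,Q_n)$ are independent, with coefficients that do not depend on $n$. Therefore
\begin{equation}\label{pair}
\text{the maximum of any two members equals } U.
\end{equation}
This holds almost everywhere, and so everywhere by (P2). In particular, at each point at most one member is smaller than $U$.

For $|z|>Z_1$ and $0<\arg z<2\pi$, let $v^{(0)}$ belong to the branch in Condition (i). Lemma \ref{lem2} and \eqref{pair} give
\begin{equation}\label{bounds}
v^{(0)}\le-M_0+C,\qquad U\le M_0+C.
\end{equation}
Since $X$ has at least two sheets, \eqref{pair} rules out $v\equiv-\infty$. If $u\equiv-\infty$, then $U=v^{(0)}$ by \eqref{pair}. In that case $U$ would be bounded above and would tend to $-\infty$ along the negative axis, contrary to (P3). Thus no member is identically $-\infty$.

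Let $W$ be the sum of $U$ and the infimum of all the members. This is a single-valued function on $\mathbb C\setminus E$. By \eqref{pair}, the infimum is attained, so $W$ is finite almost everywhere. By (P4), the sum of $U$ and the minimum of finitely many members is subharmonic. Hence $W$ is locally a decreasing limit of subharmonic functions, and is subharmonic. It is bounded above by \eqref{bounds}, so it is constant by (P3).

Subtracting one constant from $U$, $u$ and $v$, we arrange that $W=0$. Then $U\ge0$, and each member takes only the values $\pm U$. Where $U>0$, exactly one member equals $-U$. We put $M=U$ and $D=\{z\in\mathbb C\setminus E:M(z)>0\}$, and verify (a)--(c).

Let $z_0\in D$. The member that is negative at $z_0$ stays negative nearby, by upper semicontinuity, and so equals $-M$ there. Hence $D$ is open, both $M$ and $-M$ are subharmonic in $D$, and the choice of the negative member is locally constant. At its zeros $M$ is continuous, being non-negative and upper semicontinuous. Since $-M\le v^{(0)}$, the bounds \eqref{bounds} show that $M-M_0$ is bounded.

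For large $C_1$, the connected set $D_0=\{M_0>C_1\}\setminus E$ lies in $D$, and the negative member on it is $v^{(0)}$. Suppose that some component of $D$ misses $D_0$. The function equal to $M$ on that component and to $0$ elsewhere is then bounded, subharmonic and non-constant on $\mathbb C\setminus E$, contrary to (P3). So $D$ is connected. It follows that the negative member is never $u$, and that it selects a single-valued continuation $f_D$ of $f$ from $D_0$ to $D$. We have obtained a symmetric triple, with $u=M$ and with $v$ the function in (c).

\subsection{Uniqueness and convergence} Let $(D,f_D,M)$ and $(D',f_{D'},M')$ be symmetric triples, and let $v'$ be the function in (c) for the second one. Put $d=|M-M'|$ at the points of $D\cap D'$ where $f_D$ and $f_{D'}$ have the same germ, and $d=M+M'$ at all other points of $\mathbb C\setminus E$. By (a) and (b), $d$ is continuous and bounded.

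Near a point $z_0\in D$ we have $d=|M+v'|$, with $v'$ evaluated on the sheet of $f_D$. If $M+v'\ge0$ at $z_0$, then $d$ majorizes the subharmonic function $M+v'$ and agrees with it at $z_0$. Otherwise $d=M'-M$ is harmonic near $z_0$. In both cases $d$ has the sub-mean value property at $z_0$. The same holds on $D'$ by symmetry, and outside $D\cup D'$ because $d$ vanishes there. By (P3), $d$ is a constant $d_0$.

Exchanging the triples if necessary, we have $M=M'+d_0$ and $f_D=f_{D'}$ where $M_0$ is large. The set of points of $D'\cap D$ near which both identities hold is open. It is also closed in $D'$, since $M\ge M'>0$ at any of its limit points in $D'$. Hence it is all of $D'$, and $D'\subset D$.

On the sheet of $f_D$, the function $v'$ therefore equals $-M'$ throughout $D$. By the maximum principle it cannot take the value $0$ there, so $D'=D$. Finally, $D\ne\mathbb C\setminus E$ because $f$ is not single-valued. At a boundary point of $D$ outside $E$ we have $M=M'=0$, so $d_0=0$. The two triples coincide.

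The limit in Subsection \ref{limit} is thus independent of the subsequence, up to an additive constant. The statement about the zeros of $Q_n$ follows on taking Laplacians. Moreover, on the sheet of $f_D$ the left-hand side of \eqref{main} is $v_n-u_n$, and the limits $-M$ and $M$ of the two terms are harmonic in $D$. Hence \eqref{main} follows from (P5).

If $E=\{0\}$, then $(\mathbb C\setminus[0,+\infty),f,M_0)$ is a symmetric triple. Indeed, the continuations of $f$ across the positive axis from the two sides are distinct. Near that axis the function in (c) is $\mp\Im z^{1/2}$ on these two sheets, and $|\Im z^{1/2}|$ on the others.

\subsection{The cuts}\label{cuts} Let $B$ be a disc whose closure avoids $E$, and put $M_i=\max(-v^{(i)},0)$ on $B$. The sets $\{M_i>0\}$ are disjoint, $M=\sum_iM_i$, and $v^{(i)}=M-2M_i$. The functions $M$ and $M_i$ are continuous and subharmonic near $\overline B$, so their gradients are square integrable. Also $|\nabla v^{(i)}|=|\nabla M|$ almost everywhere.

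Let $\chi$ be a diffeomorphism of $B$ that is the identity near the boundary. The Laplacian of $v^{(i)}$ is a positive measure which vanishes where $M_i>0$. Testing it against $M_i\circ\chi-M_i$ gives
\[
\int_B|\nabla M_i|^2=-\int_B\nabla M_i\cdot\nabla v^{(i)}\le-\int_B\nabla(M_i\circ\chi)\cdot\nabla v^{(i)}\le\int_B|\nabla(M_i\circ\chi)|\,|\nabla M|.
\]
Summing over $i$ and applying the Cauchy--Schwarz inequality, we find that
\[
\int_B|\nabla M|^2\le\int_B|\nabla(M\circ\chi)|^2.
\]
Take $\chi(z)=z+\varepsilon\phi(z)$ with a complex test function $\phi$. After a change of variable, differentiation at $\varepsilon=0$ yields $\Re\int_B(\partial M/\partial z)^2\,\partial\phi/\partial\bar z=0$. By Weyl's lemma, $(2\,\partial M/\partial z)^2$ agrees almost everywhere with a function $\Psi$ analytic in $\mathbb C\setminus E$. Since $M$ is not constant, the zeros of $\Psi$ are isolated.

Near any other point, use the coordinate $\xi=\int\sqrt\Psi\,dz$. In it $\nabla M=(\pm1,0)$ almost everywhere. Being subharmonic, $M$ is a convex function of $\Re\xi$ with slopes $\pm1$. Its zero set is therefore locally empty or a single line $\Re\xi=\text{const}$. This completes the proof of Theorem \ref{thm1}.

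Finally, let $E$ be finite. Since $M$ extends to a non-negative subharmonic function on $\mathbb C$, Caccioppoli's inequality gives $\int_{|z|<y}|\Psi|\le C\sup_{|z|<2y}M^2\le Cy$ for $y\ge1$. Hence $\Psi$ has at most simple poles on $E$, and is $\mathcal O(1/z)$ at infinity. Around the negative axis $M-M_0$ is bounded and harmonic, so its gradient is $\mathcal O(1/|z|)$ there. Thus $\Psi(z)\sim-1/(4z)$, as stated in Remark (3).

\section{Proofs of Theorem \ref{thm2} and Corollary \ref{cor}}\label{proof2}

Put $\varepsilon=e^{2\pi i/L}$ and $\omega=\omega_1$. The function $t(w)$ is analytic in the plane cut along the rays $w_i[1,+\infty)$. By \eqref{screen}, there is a small $\alpha>0$ such that all these cuts lie in the $L$ wedges
\begin{equation}\label{wedge}
w=\varepsilon^{-l}v^{1/\mu},\qquad|\arg v|<\tfrac\pi2-2\alpha\qquad(0\le l<L).
\end{equation}
There is also an $\omega'>\omega$ such that every cut lies in $\Re v>\omega'$, with the single exception of the cut $v\ge\omega$ in the wedge $l=0$.

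The ray that defines $F_l$ bisects the gap between the wedges $l$ and $l+1$. Rotating it within this gap, we see from \eqref{F} that $F_l(u)$ is analytic for large $u$, and has the expansion $\sum c_mu^{-m}$, in the sector $S_l$ widened by $\alpha/\mu$ on each side. Define
\begin{equation}\label{fj}
f_j\left(u^L\right)=\frac1L\sum_{l=0}^{L-1}\left(\varepsilon^lu\right)^jF_l\left(\varepsilon^lu\right)\qquad\left(-\frac\alpha\mu<\arg u<\frac{2\pi}L+\frac\alpha\mu\right).
\end{equation}
Then $f_j\sim\widehat f_j$, which is Condition (i). Inversion of \eqref{fj} gives
\begin{equation}\label{inv}
F_l(u)=\sum_{j=0}^{L-1}u^{-j}f_j\left(u^L\right)\qquad(u\in S_l),
\end{equation}
where $\arg u^L$ is taken in $(0,2\pi)$.

To verify Condition (ii), let $|\arg u|$ be small and put $\zeta=u^L$. With indices read modulo $L$,
\begin{equation}\label{jumpj}
f_j(\zeta)-f_j\left(\zeta e^{2\pi i}\right)=\frac1L\sum_{l=0}^{L-1}\left(\varepsilon^lu\right)^j(F_l-F_{l-1})\left(\varepsilon^lu\right).
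\end{equation}
In the variable $v$ of \eqref{wedge}, the $l$th difference is an integral along the rays $\arg v=\pm(\frac\pi2-\alpha)$, with exponent $-zv+(\varepsilon^lu)^\nu r(t)$. We push the part of this contour in $\Re v<\omega'$ onto the line $\Re v=\omega'$. On the new contour $|v|\le\Re v/\sin\alpha$, the amplitude grows at most like a power of $v$, and $r(t)=\mathcal O(|v|)$ because $\deg r\le\deg p$. Since $u^\nu=o(z)$, the integral over the new contour is $\mathcal O(e^{-\omega''|z|})$ for some $\omega''>\omega$, provided that $|\arg z|$ is small enough.

When $l=0$, the deformation also leaves a loop around $[\omega,\omega']$. Its image in the $t$-plane is an arc of steepest descent through $t_1$, which is as short as we please if $\omega'$ is close to $\omega$. On this arc the exponent is $-z(p(t)-\xi r(t))$, where $\xi=u^{\nu-\mu}\to0$. Because $t_1$ is a simple saddle, we can write $p(t)-\xi r(t)=\omega(\xi)+y^2$. Here $y$ is a conformal coordinate near $t_1$, both $y$ and $\omega(\xi)$ are analytic in $\xi$, and $\omega(0)=\omega$. Laplace's method in the variable $y$ applies uniformly in $\xi$. Since $q(t_1)\ne0$, it shows that the integral over the arc is
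\[
A_1z^{-1/2}e^{-z\omega(\xi)}(1+o(1)),\qquad A_1\ne0.
\]
This dominates all other contributions to \eqref{jumpj}. The jump is therefore free of zeros for large $\zeta$, and its logarithm is asymptotic to $-\omega z=-\omega\zeta^{1/s}$.

For Condition (iii), return to the variable $t$. Then $F_l(u)/u$ is the integral of $\exp(-u^\mu p(t)+u^\nu r(t))q(t)$ from $0$ to infinity in a valley of the exponent. Let $p_*$ and $r_*$ be the coefficients of $t^{\deg p}$ in $p$ and $r$. By rotating the end of the contour, we can continue $F_l$ along any path on which $u^\mu p_*-u^\nu r_*\ne0$. Hence Condition (iii) holds with
\[
E=\{0\}\cup\left\{u^L:u^{\mu-\nu}=r_*/p_*\right\},
\]
which reduces to $\{0\}$ when $\deg r<\deg p$. Theorem \ref{thm2} now follows from Theorem \ref{thm1} and \eqref{inv}. For the rates, note that $\Lambda_n=2\sqrt{\omega n}$ when $k=1$.

In the setting of Corollary \ref{cor} there is no exceptional cut. The same argument gives Conditions (i) and (iii), and shows that the jump \eqref{jumpj} is $\mathcal O(e^{-\omega''|z|})$ with $\omega''>\omega$. The series $\widehat G$ is the expansion of
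\[
G(\zeta)=\frac{\omega^2}2\int_0^{+\infty}\frac{e^{-\omega\sqrt t}}{\zeta-t}dt.
\]
Rotation of the path shows that $G$ satisfies Conditions \ref{cond} with $k=\frac12$ and $E=\{0\}$, its jump being $-\pi i\omega^2e^{-\omega\sqrt\zeta}$. This jump dominates that of $f_j$. Theorem \ref{thm1} therefore applies to both $f_j+G$ and $G$, and the corollary follows by subtraction.

\section{Examples}\label{examples}

We apply Theorem \ref{thm1} to a transition region expansion and to differential equations, and then show how convergence can fail.

\subsection{The associated Anger--Weber function in its transition region} For fixed complex $\tau$, it is shown in \cite[Subsec.~4.2]{Nemes} that
\[
f(z):=\pi\rho^{1/3}\mathbf A_{-\rho}\left(\rho+\tau\rho^{1/3}\right),\qquad z=e^{\pi i}\rho^{2/3},
\]
has an asymptotic expansion $\widehat f$ in powers of $\rho^{-2/3}$, valid in closed subsectors of $|\arg\rho|<2\pi$. In terms of $z$ this sector is $-\pi/3<\arg z<7\pi/3$. Thus Condition (i) holds for the series as it stands. The representation
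\[
\pi\mathbf A_{-\rho}(x)=\int_0^{\infty-i\arg x}e^{-x\sinh t+\rho t}dt
\]
is valid for all $\rho$ and all $x\ne0$. It gives Condition (iii) with $E=\{0,\tau\}$.

For small $|\arg z|$, put $\kappa=z^{3/2}$ and $y=\kappa-\tau\kappa^{1/3}$. The points $z$ and $ze^{2\pi i}$ correspond to $\rho=e^{\mp3\pi i/2}\kappa$ and $x=e^{\mp3\pi i/2}y$. Replacing $t$ by $-t$ in the second integral, we obtain
\[
f(z)-f\left(ze^{2\pi i}\right)=-i\kappa^{1/3}\int_{-\infty+3\pi i/2}^{\infty+3\pi i/2}e^{-iy\sinh t+i\kappa t}dt.
\]
We move the contour onto the two paths of steepest descent from $t=2\pi i$, which are $t=2\pi i+h-i\arccos(h/\sinh h)$ with $h$ real. Applying \cite[Theorem 1.1]{Nemes} to each path and adding the leading terms gives
\[
f(z)-f\left(ze^{2\pi i}\right)=-2^{4/3}\pi i\left(\operatorname{Ai}\left(-2^{1/3}\tau\right)+o(1)\right)e^{-2\pi z^{3/2}}.
\]
If $\operatorname{Ai}(-2^{1/3}\tau)\ne0$, then Condition (ii) holds with $k=\frac32$ and $\omega=2\pi$. Consequently
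\[
n^{-2/3}\log\left|f_D(z)-[n/n]_{\widehat f}(z)\right|\to-6\cdot2^{1/3}M(z)
\]
in capacity in $D$. The expansion was derived for $\rho\to\infty$, but its continued fraction represents the function in the whole $z$-plane, apart from the cuts associated with the points $0$, $\tau$ and $\infty$.

\subsection{Second order linear differential equations} Consider
\[
w''(z)+A(z)w'(z)+B(z)w(z)=0,
\]
where $A$ and $B$ are complex rational functions, finite at infinity. Suppose that $\lambda^2+A(\infty)\lambda+B(\infty)$ has distinct zeros $\lambda_1$ and $\lambda_2$. The confluent Heun and spheroidal equations are of this form. By scaling $z$ we may assume that $\lambda_1-\lambda_2=1$. There are solutions
\[
w_j(z)\sim e^{\lambda_jz}z^{\mu_j}\widehat f_j(z),\qquad\widehat f_j(z)=1+\mathcal O(1/z),
\]
where the expansions hold in closed subsectors of $-\frac\pi2<\arg z<\frac{5\pi}2$ for $j=1$, and of $|\arg z|<\frac{3\pi}2$ for $j=2$ \cite[Ch.~7, \S2]{Olver}.

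The function $f(z)=e^{-\lambda_1z}z^{-\mu_1}w_1(z)$ satisfies Conditions (i) and (iii), with $E$ consisting of $0$ and the poles of $A$ and $B$. Its jump, multiplied by $e^{\lambda_1z}z^{\mu_1}$, is a solution of the equation that is $o(w_1)$ on the positive axis. It is therefore a multiple $Sw_2$, and
\[
f(z)-f\left(ze^{2\pi i}\right)=Se^{-z}z^{\mu_2-\mu_1}(1+o(1)).
\]
If $S=0$, then $f$ is analytic at infinity and $\widehat f_1$ converges. Otherwise Theorem \ref{thm1} applies with $k=\omega=1$. Thus, \emph{whenever $\widehat f_1$ diverges, its diagonal Pad\'e approximants converge in capacity to $f_D$}, with error $\exp(-(4+o(1))\sqrt n\,M(z))$. No restriction is placed on the number, position or type of the finite singularities.

\subsection{Failure of convergence to the sum}\label{fail} We use two classical facts \cite{Stieltjes,Akhiezer}. By Krein's criterion, a density $\varrho$ on $(0,+\infty)$ has an indeterminate Stieltjes moment problem if $\int_0^\infty|\log\varrho(t)|\,t^{-1/2}(1+t)^{-1}dt<\infty$. In the indeterminate case, the even and the odd convergents of the Stieltjes continued fraction tend to functions meromorphic in the whole plane.

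Take $\varrho(t)=\exp(-t^k)$ with $0<k<\frac12$. Its Cauchy transform satisfies all of Conditions \ref{cond} except the bound on $k$. It is multivalued, so none of its branches can agree on an open set with the limit of the approximants. This proves Remark (4).

Pad\'e summation can also fail for a polynomial phase. We have
\[
z\int_0^{+\infty}e^{-z(t+t^4)}dt\sim\sum_{m=0}^\infty\frac{(-1)^m(4m)!}{m!\,z^{3m}}.
\]
The numbers $(4m)!/m!=256^m(\frac14)_m(\frac12)_m(\frac34)_m$ are the moments of a multiple of a product of three independent gamma variables. The logarithm of its density is $\mathcal O(t^{1/3}+|\log t|)$, so Krein's criterion applies. The approximant $[n/n]$ in $z$ is the diagonal approximant of order $\lfloor n/3\rfloor$ in $z^3$, and hence has a meromorphic limit. The left-hand side, however, behaves like $\Gamma(\frac54)z^{3/4}$ at the origin. In this example the three singulants form an equilateral triangle centred at $0$.

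\section{Conclusion}\label{conclusion}

In the summation of divergent series by continued fractions, positivity can be replaced by two properties that are natural in asymptotic analysis: one exponential dominates the Stokes jump, and the sum has few singularities. Under these hypotheses the main features of Stahl's theorem persist, with a Martin function in place of the Green function and $\Lambda_n$ in place of $n$. For polynomial data, every expansion \eqref{F} can be summed by Pad\'e approximants, either directly or after the modification in Corollary \ref{cor}.

We have not determined the behaviour of the unmodified approximants when several saddles compete and \eqref{screen} fails. The jump may then have infinitely many zeros near the Stokes line, and our proof of Lemma \ref{lem2} does not apply. Subsection \ref{fail} shows that some hypothesis is needed. It would be interesting to know whether it is enough for the singulants to lie in an open half-plane bounded by a line through the origin. We have also not excluded spurious poles, so the convergence proved here is in capacity, as it is in Stahl's theorem.

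\appendix

\section{Basic properties of subharmonic functions}\label{appA}

The following facts are used in Section \ref{proof1}.

\smallskip\noindent(P1) Let a sequence of subharmonic functions on a connected Riemann surface be locally uniformly bounded above. Then it tends to $-\infty$ locally uniformly, or it has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function. See \cite[Theorem 4.1.9]{Hormander}, applied in coordinate discs.

\smallskip\noindent(P2) A subharmonic function is approximately continuous at every point, as a map into $[-\infty,+\infty)$. This follows from upper semicontinuity and the sub-mean value inequality. Hence an identity between finite sums, maxima and minima of subharmonic functions holds everywhere if it holds almost everywhere.

\smallskip\noindent(P3) Removing a closed set $E$ of capacity zero from a domain leaves it connected. A subharmonic function that is bounded above on $\mathbb C\setminus E$ is constant \cite[\S3.6]{Ransford}.

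\smallskip\noindent(P4) Let $U,h_1,\dots,h_J$, $J\ge2$, be subharmonic in a plane domain, none identically $-\infty$. If $\max(h_i,h_j)=U$ whenever $i\ne j$, then $U+\min_ih_i$ is subharmonic.

This is the lemma of Eremenko and Sodin \cite{ES}, in the generality proved in \cite{EFS}. The main theorem of \cite{EFS} concerns a finite family of differences of subharmonic functions in the plane. It states that the Riesz charge of the lower envelope of the family is the infimum of the charges of the lower envelopes of its pairs. For the family $U+h_i$, the envelope of a pair is $h_i+h_j$, whose charge is non-negative. Together with (P2), this gives (P4).

\smallskip\noindent(P5) Let $H_n$ be analytic in a domain, and let $\Lambda_n\to\infty$. If $\Lambda_n^{-1}\log|H_n|$ converges in $L^1_{\rm loc}$ to a harmonic function $h$, then it converges to $h$ in capacity. The same holds if the $H_n$ are divided by a fixed analytic function.

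To see this, fix a relatively compact subdomain, and let $B_n$ be the monic polynomial formed from the zeros of $H_n$ in it. Convergence of the Laplacians gives $\deg B_n=o(\Lambda_n)$. The harmonic functions $\Lambda_n^{-1}\log|H_n/B_n|$ therefore tend to $h$ in $L^1$, and so locally uniformly. Finally, $\log|B_n|\le o(\Lambda_n)$ in the subdomain, and the set $\{|B_n|\le e^{-\varepsilon\Lambda_n}\}$ has capacity $\exp(-\varepsilon\Lambda_n/\deg B_n)\to0$.

\section{Proof of Lemma \ref{lem1}}\label{appB}

We compare $\varphi$ with the function obtained when $T(x)$ is replaced by $\gamma x^k$. Extend $T$ by zero to $(0,\sigma)$. Since $\frac1\pi\int_0^1(x-t)^{-1}dm(t)=(x(x-1))^{-1/2}$, formula \eqref{g} gives
\begin{equation}\label{h}
\varphi(x)=-n\int_1^x\sqrt{\frac{y-1}y}\,h(y)dy,\qquad h(x)=\frac1\pi\int_0^1\frac{T(x)-T(t)}{x-t}dm(t).
\end{equation}
Let $\varphi_0$ and $h_0$ be defined by \eqref{h} with $\gamma x^k$ in place of $T(x)$. For $y>0$, put
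\[
H(y)=\int_0^1(y+t)^{k-1}dm(t).
\]
For $y\le2$ we have $H(y)\asymp1$ if $k>\frac12$, and $H(y)\asymp\log(4/y)$ if $k=\frac12$. For $y\ge\frac12$ we have $H(y)\asymp y^{k-1}$. As $y\to0$, $H(y)$ is asymptotic to $\sqrt\pi\,\Gamma(k-\frac12)/\Gamma(k)$ or to $\log(1/y)$ in the two cases. It follows that, for fixed $K$,
\begin{equation}\label{H}
H(K\sigma)\sim H(\sigma),\qquad\sigma^{k-1/2}=o(H(\sigma)),\qquad\Lambda_n\sim\frac{n\gamma H(\sigma)}{\pi\sqrt{a_n}}.
\end{equation}
The identity $(x^k-t^k)/(x-t)=k\int_0^1(t+y(x-t))^{k-1}dy$ shows that
\begin{equation}\label{h0}
|h_0(x)|\asymp H(|x|),\qquad|\arg h_0(x)|\le|k-1|\delta\qquad(|\arg x|\le\delta).
\end{equation}

We next prove that
\begin{equation}\label{ratio}
h(x)/h_0(x)\to1\qquad\text{uniformly in } \Sigma.
\end{equation}
Let $S(x)=T(x)-\gamma x^k$. By Condition (ii), Cauchy's estimate and $\beta_n\to1$,
\[
|S(x)|+|xS'(x)|\le\left(e(|x|/\sigma)+o(1)\right)|x|^k\qquad(|x|\ge0.9\sigma,\ |\arg x|\le\delta),
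\]
where $e$ is a bounded function tending to zero at infinity. This refers to the analytic function $T$. On the interval where $T$ has been replaced by zero, $|S(t)|=\gamma t^k$.

For $|x|/2\le t\le2|x|$ we use the bound on $S'$. For other $t$ we use the bound on $S$ and the inequality $|x-t|\ge(|x|+t)/3$. This gives
\[
\left|\frac{S(x)-S(t)}{x-t}\right|\le C(|x|+t)^{k-1}\qquad(x\in\Sigma,\ 0<t<1).
\]
Moreover, $C$ can be replaced by an arbitrarily small number when $|x|+t\ge K\sigma$, provided that $K$ and $n$ are large. The range $|x|+t<K\sigma$ contributes $\mathcal O(\sigma^{k-1/2})=o(H(|x|))$ to $h-h_0$. In view of \eqref{h0}, this proves \eqref{ratio}.

The estimate \eqref{D} is now immediate. For \eqref{C}, integrate \eqref{h} along the segment from $1$ to $x$. The phase of $\sqrt{(y-1)/y}\,h(y)dy$ is at most $(k+3)\delta+o(1)$ in absolute value, and its modulus is comparable with $|y-1|^{1/2}|y|^{k-3/2}|dy|$. This gives \eqref{C}.

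To prove \eqref{A}, we show that
\begin{equation}\label{gp}
g'(x)\sim-\frac{n\gamma H(\sigma)}{2\pi\sqrt{-x}}
\end{equation}
uniformly for $|x|\le K\sigma$, provided that $x\in\Sigma$ or $|\arg x|\ge\delta$. In $\Sigma$ this follows from $2g'=\varphi'+nT/x$, from \eqref{H} and \eqref{ratio}, and from $h_0(x)\sim\gamma H(\sigma)/\pi$. For $|\arg x|\ge\delta$ we use \eqref{g}, in which $|x-t|\ge ct$. There the range $t\le K'\sigma$ contributes $\mathcal O(\sigma^{k-1/2})$ to the integral. On the rest, the ratio of $T(t)/(t-x)$ to $\gamma t^{k-1}$ is as close to $1$ as we please when $K'$ and $n$ are large. This proves \eqref{gp}.

Since $g_+(0)-g_-(0)=2\pi in$, equation \eqref{jump} gives $\Re g(0)=\frac12\Re V_n(\sigma)=\mathcal O(1)$. Integrating \eqref{gp} from $0$ along the negative axis and then along a circle, and using \eqref{H}, we obtain \eqref{A}.

It remains to prove \eqref{B}. We treat the upper half of $\mathbf L(\delta)$, the lower half being analogous. On $(0,1)$ we have $\Re\varphi_0=0$. The derivative of $\Re\varphi_0$ with respect to $\Im x$ is $n\Re\big(\sqrt{(1-x)/x}\,h_0(x)\big)$. By \eqref{h0},
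\begin{equation}\label{phi0}
\Re\varphi_0(x)\asymp n\,\Im x\,|1-x|^{1/2}|x|^{-1/2}H(|x|).
\end{equation}
Outside $\mathbf L(\delta/4)$ we have $\Im x\asymp|x||1-x|$, so this quantity is comparable with $n|x|^{1/2}|1-x|^{3/2}H(|x|)$.

If $\Re x\ge\frac12$, integration from $1$ and \eqref{ratio} give $\varphi-\varphi_0=o(n|1-x|^{3/2})$. If $\Re x<\frac12$, we integrate radially from the circle of radius $2\sigma$. On that circle both $\Re\varphi$ and $\Re\varphi_0$ are $\mathcal O(n\sigma^{1/2}H(\sigma))$, by \eqref{A} and \eqref{phi0}. Hence
\[
|\Re(\varphi-\varphi_0)(x)|\le o\left(n|x|^{1/2}H(|x|)\right)+Cn\sigma^{1/2}H(\sigma).
\]
For $|x|\ge K_0\sigma$, the last term is at most $CK_0^{-1/2}\log K_0$ times $n|x|^{1/2}H(|x|)$. If $K_0$ is large enough, then $\Re\varphi\ge\frac12\Re\varphi_0$ in both cases. Since $H\ge c$ on $(0,1]$, the estimate \eqref{B} follows.

\end{document}
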